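# Existence of a Unique Global Solution to the Maxwell–Hartree–Fock Initial Value Problem for an Infinite Electron Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinitely many electrons that fill three-dimensional space at positive density and interact through the unscreened Coulomb force. For arbitrarily large local perturbations of a stationary state, we prove that the time-dependent Hartree and Hartree–Fock equations have a unique global solution, with or without coupling to the self-generated magnetic field. No spectral gap is needed. In the electrostatic Hartree model we also prove that the Fermi sea is stable. The proof combines a change of gauge with a contraction mapping argument in a weak metric.

## 1. Introduction

In Coulomb gauge, the Maxwell–Hartree–Fock system for an infinite gas of electrons in $\mathbb R^3$ is

$$
\begin{aligned}
i\partial_t\gamma&=\big[(p-A)^2+v_0+u+\varphi-\kappa K_\gamma,\ \gamma\big],\\
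-\Delta\varphi&=\rho_\gamma-\rho_{\gamma_0}-n,\\
\Box A&=\theta PJ[\gamma,A],\qquad \operatorname{div}A=0 .
\end{aligned}\tag{1}
$$

The unknowns are the density matrix $\gamma(t)\ge0$, a bounded operator on $L^2(\mathbb R^3)$, and the real potentials $\varphi$ and $A$. We write $p=-i\nabla$ and $\Box=\partial_t^2-\Delta$, and $P$ is the Helmholtz projection onto divergence free fields. The density, the current and the kernel of the exchange operator are

$$
\rho_\gamma(x)=\gamma(x,x),\qquad J[\gamma,A](x)=2\operatorname{Re}\big((p-A)\gamma\big)(x,x),\qquad K_\gamma(x,y)=\frac{\gamma(x,y)}{4\pi|x-y|}.
$$

The operator $\gamma_0$ is a stationary background state, in general of infinite trace, and $v_0$ is the total electrostatic potential of the background. The functions $u$ and $n$ describe a fixed local defect. The parameters $\kappa,\theta\in\{0,1\}$ switch the exchange term and the magnetic field on or off, and we take $A=0$ when $\theta=0$. Physical constants are set to one; their size plays no role.

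The simplest case of (1) is the Hartree equation

$$
i\partial_t\gamma=\big[-\Delta+w*(\rho_\gamma-\rho_{\gamma_0}),\gamma\big],\qquad \gamma_0=g(p),\tag{2}
$$

with $w=1/(4\pi|x|)$. Lewin and Sabin [13] proved global well-posedness of (2) and stability of the Fermi sea for $w\in L^1\cap L^\infty$. De Suzzoni [7] and Chen, Hong and Pavlović [5] treated the contact interaction, and Hadama and Hong [8] treated interactions given by finite measures. An exchange term was included in [6] for short range forces and small perturbations. None of these works covers the Coulomb potential, for which Nguyen and You [16] studied the linearized equation. Global nonlinear results with Coulomb forces are known when the background has a spectral gap, namely for insulating crystals [3] and for the Dirac vacuum with an ultraviolet cutoff [9].

The coupling to Maxwell's equations has been studied for finitely many particles. For one particle, Nakamura and Wada obtained local [14] and global [15] solutions, and Bejenaru and Tataru [1] reached the energy space. For $N$ particles with Coulomb interactions, Petersen [17] constructed unique local solutions, and Kieffer [11] constructed global weak solutions in the presence of spin. To our knowledge, the global Cauchy problem for a gapless infinite gas with Coulomb forces has remained open, even for (2). We solve it for all four models contained in (1).

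Let $\mathcal L^2$ be the Hilbert–Schmidt class on $L^2(\mathbb R^3)$, and let $\mathcal H^s$ consist of the $Z$ with $(1-\Delta)^{s/2}Z\in\mathcal L^2$. Let $\mathcal B^k$ be the space of bounded operators $L^2\to H^k$, and put $\dot H^1=\{f\in L^6:\nabla f\in L^2\}$. We assume the following throughout.

**(B1)** The functions $v_0\in W^{1,\infty}$, $u\in W^{1,4/3}$ and $n\in H^1$ are real.

**(B2)** The operator $\gamma_0\geq0$ has a real kernel and $\gamma_0^{1/2}\in\mathcal B^4$. It commutes with $h=-\Delta+v_0-\kappa K_{\gamma_0}$, and $h\gamma_0^{1/2}\in\mathcal B^4$.

The operator $K_{\gamma_0}$ is bounded by Lemma 7 below. We put $Y(t)=\gamma_0^{1/2}e^{-ith}$, so that $YY^*=\gamma_0$ and $i\partial_tY=hY$.

A *solution* of (1) on $I=[0,T]$ or $[0,\infty)$ is a triple $(\gamma,\varphi,A)$ with the following properties. The potentials $\varphi\in C(I;\dot H^1)$ and $A\in C(I;H^{3/2})\cap C^1(I;H^{1/2})$ satisfy the field equations. The state is $\gamma=\Psi\Psi^*$, where

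$$
\Psi=e^{-i\Lambda}(Y+Z),\qquad \Lambda(t)=\int_0^t(1-\Delta)^{-1}(\varphi(s)-n)\,ds,\qquad Z\in C(I;\mathcal H^2)\cap C^1(I;\mathcal L^2).\tag{3}
$$

Finally, for every $f\in L^2$, the function $\Psi f$ solves the Schrödinger equation with the Hamiltonian appearing in (1).

**Theorem 1.** *Let $\gamma^{\rm in}=X_0X_0^*$ with $X_0-\gamma_0^{1/2}\in\mathcal H^2$. Assume that the Coulomb energy is finite, in the sense that $\rho_{\gamma^{\rm in}}-\rho_{\gamma_0}-n=-\Delta\varphi_0$ for some $\varphi_0\in\dot H^1$. Let $(A_0,A_1)\in H^{3/2}\times H^{1/2}$ be real and divergence free, and zero if $\theta=0$. Then (1) has a solution on $[0,\infty)$ with*

$$
\gamma(0)=\gamma^{\rm in},\qquad A(0)=A_0,\qquad \partial_tA(0)=A_1,
$$

*and it is the only such solution on any interval $[0,T]$. The operator $\gamma(t)$ is unitarily equivalent to $\gamma^{\rm in}$, and*

$$
\|\nabla\varphi(t)\|_{L^2}+\|A(t)\|_{H^1}+\|\partial_tA(t)\|_{L^2}\le Ce^{Ct}.
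$$

For the Fermi sea the exponential bound can be replaced by a uniform one.

**Theorem 2.** *Let $\kappa=\theta=0$, $u=n=0$ and $\gamma_0=\mathbf 1_{(-\infty,\mu]}(h)$. Let $k_\pm\geq0$ be the positive and negative parts of $h-\mu$, and define the relative kinetic energy of $0\le\gamma\le1$ by*

$$
\mathcal T(\gamma)=\operatorname{Tr}k_+^{1/2}\gamma k_+^{1/2}+\operatorname{Tr}k_-^{1/2}(1-\gamma)k_-^{1/2}\in[0,\infty].
$$

*If $\gamma^{\rm in}\le1$, then the solution of Theorem 1 satisfies, for all $t\ge0$,*

$$
\mathcal T(\gamma(t))+\tfrac12\|\nabla\varphi(t)\|_{L^2}^2\le\mathcal T(\gamma^{\rm in})+\tfrac12\|\nabla\varphi_0\|_{L^2}^2 .
$$

**Remark 3.** The assumptions cover the following cases.

- *Jellium.* Take $v_0=0$ and $\gamma_0=g(p)$, where $g$ is even and $0\le g(\xi)\le C(1+|\xi|)^{-12}$. This includes the Fermi gas at any temperature. No monotonicity or stability of $g$ is required.
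- *Crystals, including metals.* Take $\kappa=0$, let $v_0$ be smooth with bounded derivatives, and let $\gamma_0=g(h)$ with $0\le g(E)\le C(1+|E|)^{-6}$.
- *Point impurities.* A charge $z$ at the origin corresponds to $n=z\chi$ and $u=-z(w-w*\chi)$, where $w$ is the Coulomb potential and $\chi\in C_0^\infty$ is radial with integral one. Finitely many such charges may be added.

One may take $X_0=(\gamma^{\rm in})^{1/2}$. If $\gamma^{\rm in}$ and $\gamma_0$ are projections, the condition on $X_0$ then reads $\gamma^{\rm in}-\gamma_0\in\mathcal H^2$.

**Remark 4.** Our data are more regular than the finite relative energy data of [13], and we do not treat that whole class. We do not allow infinitely many point nuclei, and we neglect spin. Continuous dependence on the data is proved in a weaker norm only (Lemma 14).

**Remark 5.** The local theory uses the method of Petersen [17], which builds on [14]. One controls the $H^2$-norm through the time derivative, using Kato's evolution operators. One then contracts in a weaker metric, where the Helmholtz projection removes the term in which a derivative falls on a difference. This suits our problem because the forcing produced by the background is not in $\mathcal H^2$, whereas its time derivative is in $\mathcal L^2$.

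Three further ideas are borrowed. Perturbing a square root of $\gamma_0$ and applying Gronwall's inequality to a non-conserved energy was done for the contact interaction in [7], in the language of random fields. Splitting the Coulomb force into a screened potential and a longitudinal vector potential goes back to Bohm and Pines [2]. Using Strichartz estimates on short intervals follows Koch and Tzvetkov [12] and, for the Maxwell–Schrödinger system, [15].

Section 2 introduces the gauge in which we work, and Section 3 contains the basic estimates. The linear equations are treated in Sections 4 and 5. Local existence and uniqueness are proved in Sections 6 and 7. Sections 8 and 9 complete the proof of Theorem 1, and Section 10 proves Theorem 2.

We identify an operator $Z$ with the $L^2$-valued function $x\mapsto Z(x,\cdot)$. Then $|Z|$ and $\langle Z,Z'\rangle$ denote the pointwise norm and inner product, the latter antilinear in the first entry. We write $\|Z\|_r$ for the $L^r$-norm of $|Z|$ and $\mathcal L^r$ for the corresponding space. Thus $\|Z\|_2$ is the Hilbert–Schmidt norm, with inner product $(Z,Z')$, while $\|Z\|$ is the operator norm. A dot denotes $\partial_t$, and $\mathcal G=(1-\Delta)^{-1}$. Constants may depend on the background and the defect.

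Since $H^2\subset L^\infty$, we have $\mathcal H^2\subset\mathcal B^2\subset\mathcal L^\infty$. By (B2), $Y$ and $\dot Y$ are bounded in $\mathcal B^4$ uniformly in time. Hence they are bounded in $\mathcal L^\infty$ together with two spatial derivatives. Since $\gamma_0$ is real, $\operatorname{Im}\langle Y,\nabla Y\rangle=0$.

## 2. Motivation for the Gauge

Suppose we looked for $\Psi$ in the form $Y+Z$. Then $Z$ would be forced by $\varphi Y$, and $\|\varphi Y\|_2^2=\int\varphi^2\rho_{\gamma_0}$. This is infinite for a Coulomb tail $\varphi\sim|x|^{-1}$. The force $\nabla\varphi$, however, is square integrable. We therefore move the long range part of $\varphi$ into the vector potential, which is the purpose of $\Lambda$ in (3). Put

$$
X=Y+Z,\qquad a=\nabla\Lambda,\qquad \mathcal A=A+a,\qquad D=p-\mathcal A,
$$

$$
Q=XX^*-\gamma_0=ZX^*+YZ^*,\qquad \varrho=|X|^2-|Y|^2,\qquad V=\mathcal G\varrho .
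$$

As we verify in Lemma 8, the system (1) becomes

$$
\begin{aligned}
i\partial_tX&=HX,\qquad H=D^2+v_0+u+V-\kappa K_{XX^*},\\
\Box A&=\theta PJ,\\
\partial_t^2a&=\mathcal G(1-P)J,
\end{aligned}\tag{4}
$$

where $J=2\operatorname{Im}\langle X,\nabla X\rangle-2\mathcal A|X|^2$. Only the screened potential $V$ remains in $H$. Subtracting the equation for $Y$ gives

$$
i\dot Z=HZ+\Sigma Y=H_{\mathcal A}Z+(R_{\mathcal A}+u)Y+\mathcal N(Y,Z),\tag{5}
$$

where

$$
\begin{aligned}
R_{\mathcal A}&=D^2-p^2=2i\mathcal A\cdot\nabla+i\operatorname{div}\mathcal A+|\mathcal A|^2=-D\cdot\mathcal A-\mathcal A\cdot p,\\
H_{\mathcal A}&=D^2+v_0+u,\\
\Sigma&=H-h=R_{\mathcal A}+u+V-\kappa K_Q,\\
\mathcal N(Y,Z)&=VX-\kappa\big(K_{XX^*}X-K_{YY^*}Y\big).
\end{aligned}\tag{6}
$$

A *strong solution* of (4) is a solution $(Z,A,a)$ with

$$
Z\in C(I;\mathcal H^2)\cap C^1(I;\mathcal L^2),\qquad A\in C(I;H^{3/2})\cap C^1(I;H^{1/2}),\qquad a\in C^1(I;H^2),
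$$

where $PA=A$ and $Pa=0$. Its *strong norm* at a given time is

$$
\|Z\|_{\mathcal H^2}+\|A\|_{H^{3/2}}+\|\dot A\|_{H^{1/2}}+\|a\|_{H^2}+\|\dot a\|_{H^2}.
$$

## 3. Preliminaries

We use the Sobolev inequalities for Hilbert space valued functions, together with the Agmon and diamagnetic inequalities

$$
\|Z\|_\infty\le C\|Z\|_{\mathcal H^1}^{1/2}\|Z\|_{\mathcal H^2}^{1/2},\qquad \big|\nabla|Z|\big|\le|DZ|.\tag{7}
$$

**Lemma 6.** *Let $\|\mathcal A\|_{H^1},\|\mathcal A'\|_{H^1}\le M$.*

*(a) The operator $H_{\mathcal A}$ is self-adjoint in $\mathcal L^2$ with domain $\mathcal H^2$. Its graph norm is equivalent to the $\mathcal H^2$-norm, with constants depending only on $M$. Moreover $\|(R_{\mathcal A}+u)Y\|_2+\|(R_{\mathcal A}+u)\dot Y\|_2\le C_M$.*

*(b) If $\|Z\|_{\mathcal H^1}\le M$, then $\|J\|_{H^{-1/2}}\le C_M$. If $\|Z\|_{\mathcal H^2}\le M$, then $\|J\|_{H^1}\le C_M$.*

*(c) If $\|Z\|_{\mathcal H^2},\|Z'\|_{\mathcal H^2}\le M$, then the corresponding currents satisfy $J-J'=\nabla f+r$ with*

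$$
\|f\|_{L^2}+\|r\|_{L^2+L^{4/3}}\le C_M\big(\|Z-Z'\|_2+\|\mathcal A-\mathcal A'\|_{L^2}\big).
$$

*Proof.* The functions $\operatorname{div}\mathcal A$, $|\mathcal A|^2$ and $u$ are bounded in $L^2$. Hence

$$
\|(R_{\mathcal A}+u)Z\|_2\le C_M(\|\nabla Z\|_3+\|Z\|_\infty)\le\varepsilon\|Z\|_{\mathcal H^2}+C_{M,\varepsilon}\|Z\|_2 .
$$

The Kato–Rellich theorem and the bounds on $Y$ and $\dot Y$ give (a).

Since the background carries no current,

$$
J=2\operatorname{Im}\big(\langle Z,\nabla X\rangle+\langle Y,\nabla Z\rangle\big)-2\mathcal A|X|^2 .
$$

If $Z\in\mathcal H^1$, then $|Z||\nabla Z|\in L^{3/2}\subset H^{-1/2}$, and all other terms are in $L^2$. If $Z\in\mathcal H^2$, then $X\in\mathcal L^\infty$ and $\nabla Z\in\mathcal L^4$. Leibniz' rule and $\mathcal A\in L^4$ then give $J\in H^1$. This proves (b).

For (c), put $\zeta=Z-Z'$ and move the derivative off $\zeta$. We obtain $f=2\operatorname{Im}\langle X',\zeta\rangle$ and

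$$
r=2\operatorname{Im}\langle\zeta,\nabla X+\nabla X'\rangle-2(\mathcal A-\mathcal A')|X|^2-2\mathcal A'\operatorname{Re}\langle X+X',\zeta\rangle .
$$

The claim follows from Hölder's inequality, as $\nabla Z$, $\nabla Z'$ and $\mathcal A'$ are bounded in $L^4$. $\square$

**Lemma 7.** *For $S\in\mathcal H^1$, real $\mathcal A\in H^1$ and $Y_1,Y_2\in\mathcal B^2$,*

$$
\|K_S\|_2\le\|(p-\mathcal A)S\|_2,\qquad \|K_{Y_1Y_2^*}\|\le C\|Y_1\|_{\mathcal B^2}\|Y_2\|_{\mathcal B^2}.\tag{8}
$$

*If $Y_1,Y_2$ are bounded by $M$ in $\mathcal B^2$ and $Z_1,Z_2$ are bounded by $M$ in $\mathcal H^1$, then*

$$
\|\mathcal N(Y_1,Z_1)-\mathcal N(Y_2,Z_2)\|_2\le C_M\big(\|Y_1-Y_2\|_{\mathcal B^2}+\|Z_1-Z_2\|_2\big).\tag{9}
$$

*Proof.* The first bound in (8) is Hardy's inequality in $x$ for fixed $y$, combined with the diamagnetic inequality. For the second, split the Coulomb potential into $e^{-|x|}/(4\pi|x|)\in L^1$ and a remainder with the integrable Fourier transform $|\xi|^{-2}(1+|\xi|^2)^{-1}$. The first part contributes at most $\|Y_1\|_\infty\|Y_2\|_\infty$, by Schur's test. The second part is an integrable superposition of the operators $e^{i\xi\cdot x}Y_1Y_2^*e^{-i\xi\cdot x}$.

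The map $\mathcal N$ is a finite sum of trilinear terms

$$
\big(\mathcal G\langle U_2,U_1\rangle\big)U_3\qquad\text{and}\qquad K_{U_1U_2^*}U_3,
$$

in which each $U_j$ is $Y$ or $Z$ and at least one is $Z$. It suffices to bound each term in $\mathcal L^2$ when one chosen $Z$-factor is measured in $\mathcal L^2$, the other $Z$-factors in $\mathcal H^1\subset\mathcal L^6$, and the $Y$-factors in $\mathcal B^2\subset\mathcal L^\infty$. The kernel of $\mathcal G$ lies in $L^1\cap L^{3/2}$.

Suppose the chosen factor is $U_1$; the case of $U_2$ is symmetric. Then $\langle U_2,U_1\rangle$ lies in $L^2$ or $L^{3/2}$. So $\mathcal G\langle U_2,U_1\rangle\in L^2\cap L^3$, which bounds the first term. Applying (8) to the adjoint gives

$$
\|K_{U_1U_2^*}\|_2\le\|U_1\|_2\|pU_2\|,
$$

which bounds the second, since $U_3$ is a bounded operator.

Suppose the chosen factor is $U_3$. Then $\langle U_2,U_1\rangle$ lies in $L^3$, $L^6$ or $L^\infty$, so $\mathcal G\langle U_2,U_1\rangle$ is bounded. The operator $K_{U_1U_2^*}$ is bounded by the last display or its symmetric version if $U_1$ or $U_2$ is a $Z$-factor, and by (8) otherwise. $\square$

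We apply (9) to translates in time and in space, noting that $\mathcal N$ commutes with spatial translations and that $\mathcal N(Y,0)=0$. If $\|Z(t)\|_{\mathcal H^1}\le M$ and $Z$ is Lipschitz in $\mathcal L^2$, this gives

$$
\|\mathcal N\|_{\mathcal H^1}\le C_M,\qquad \|\partial_t\mathcal N\|_2\le C_M(1+\|\dot Z\|_2).\tag{10}
$$

The same estimates show that $V$ and $K_Q$ are Lipschitz in time with values in $L^2$ and $\mathcal L^2$, respectively.

The data of Theorem 1 correspond to

$$
Z(0)=X_0-\gamma_0^{1/2},\qquad (A,\dot A)(0)=(A_0,A_1),\qquad a(0)=0,\qquad \dot a(0)=\nabla\mathcal G(\varphi_0-n).\tag{11}
$$

**Lemma 8.** *Through (3), solutions of (1) with initial amplitude $\Psi(0)=X_0$ correspond to strong solutions of (4) with data (11). For these, $X^*X$ is independent of time and*

$$
\operatorname{div}\dot a=n-V,\qquad \nabla\varphi=\dot a+\nabla V.\tag{12}
$$

*Proof.* Suppose $X$ solves the first equation of (4). Since $H$ is symmetric, $\|X(t)f\|_{L^2}$ is constant for each $f$, so $X^*X$ is constant. Also $\partial_t|X|^2=2\operatorname{Im}\langle X,HX\rangle$. The real potentials do not contribute. Neither does the exchange term, because

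$$
\langle X,K_{XX^*}X\rangle(x)=\int\frac{|(XX^*)(x,y)|^2}{4\pi|x-y|}\,dy
$$

is real. Thus $\dot\varrho+\operatorname{div}J=0$.

If $\Lambda\in\dot H^1$ and $\nabla\Lambda\in H^2$, then $\Lambda$ is bounded and $e^{\pm i\Lambda}$ preserves $H^2$. Passing from $\Psi$ to $X=e^{i\Lambda}\Psi$ replaces $(\varphi,A)$ by $(\varphi-\dot\Lambda,A+\nabla\Lambda)$. It conjugates the exchange operator and leaves the density and the current unchanged.

Given a solution of (1), Poisson's equation and (3) give $(1-\Delta)(\varphi-\dot\Lambda)=\varrho$. Hence $\varphi-\dot\Lambda=V$, which yields the first equation of (4) and both identities in (12). The continuity equation then gives $\operatorname{div}\ddot a=\mathcal G\operatorname{div}J$. Since $a$ is a gradient field in $L^2$, this is the last equation of (4).

Conversely, for a strong solution, $\partial_t(\operatorname{div}\dot a+V)=\mathcal G(\operatorname{div}J+\dot\varrho)=0$. By (11), $\operatorname{div}\dot a+V=n$ initially and hence always. Write $a=\nabla\Lambda$ with $\Lambda\in C^1(I;\dot H^1)$, and put $\varphi=\dot\Lambda+V$. Then $-\Delta\varphi=\varrho-n$ and $(1-\Delta)\dot\Lambda=\varphi-n$, so (3) defines a solution of (1). $\square$

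## 4. The Schrödinger Equation

We need the following case of Kato's theorem, in which his family of isomorphisms is $H(t)+i$. See also [17, Section 4].

**Theorem 9** ([10, Theorem I]). *Let $\mathcal Y$ be a Hilbert space, densely and continuously embedded in a Hilbert space $\mathcal X$. Let $H(t)$, $t\in[0,T]$, be self-adjoint in $\mathcal X$ with domain $\mathcal Y$, and of class $W^{1,1}$ in $t$ as bounded operators $\mathcal Y\to\mathcal X$. Then there is a unitary propagator $\mathscr U(t,s)$, strongly continuous on $\mathcal X$ and on $\mathcal Y$, with $i\partial_t\mathscr U(t,s)y=H(t)\mathscr U(t,s)y$ for $y\in\mathcal Y$.*

**Corollary 10.** *Under these assumptions, let $F\in W^{1,1}([0,T];\mathcal X)$ and $\xi(0)\in\mathcal Y$. Then $i\dot\xi=H\xi+F$ has a unique solution in $C([0,T];\mathcal Y)\cap C^1([0,T];\mathcal X)$, and*

$$
\|\xi(t)\|_{\mathcal X}\le\|\xi(0)\|_{\mathcal X}+\int_0^t\|F\|_{\mathcal X},\qquad
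\|\dot\xi(t)\|_{\mathcal X}\le\|\dot\xi(0)\|_{\mathcal X}+\int_0^t\|\dot H\xi+\dot F\|_{\mathcal X}.\tag{13}
$$

*Proof.* The function $\eta=(H+i)^{-1}F$ belongs to $W^{1,1}([0,T];\mathcal Y)$. The equation is equivalent to

$$
(i\partial_t-H)(\xi+\eta)=i\dot\eta+i\eta .
$$

Duhamel's formula gives a solution $\xi\in C([0,T];\mathcal Y)$, and the equation shows that $\dot\xi$ is continuous in $\mathcal X$. The symmetry of $H$ gives the first inequality, and hence uniqueness. For the second, apply the first to $\xi(\cdot+\varepsilon)-\xi$, divide by $\varepsilon$ and let $\varepsilon\to0$. $\square$

We apply this to $H_{\mathcal A}$ with $\mathcal X=\mathcal L^2$ and $\mathcal Y=\mathcal H^2$. Its time derivative is

$$
\dot R_{\mathcal A}=2i\dot{\mathcal A}\cdot\nabla+i\operatorname{div}\dot a+2\mathcal A\cdot\dot{\mathcal A}.\tag{14}
$$

Suppose $\|\mathcal A\|_{H^1}+\|\dot{\mathcal A}\|_{H^{1/2}}+\|\dot a\|_{H^1}\le M$. Since $H^{1/2}\subset L^2\cap L^3$, we have $\|\dot R_{\mathcal A}Z\|_2\le C_M\|Z\|_{\mathcal H^2}$ and $\|\dot R_{\mathcal A}Y\|_2\le C_M$. So the corollary applies, and $(R_{\mathcal A}+u)Y$ is an admissible forcing term.

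## 5. The Klein–Gordon Equation

We use two cases of the Strichartz estimate for this equation.

**Lemma 11** ([14, Lemma 4.1]). *Let $k\in\{0,1\}$ and $\mathcal W^k=H^{k+1/2}\times H^{k-1/2}$. On an interval $I$ of length at most one with left endpoint $t_0$, the solution of $(\Box+1)B=F_1+F_2$ satisfies $(B,\dot B)\in C(I;\mathcal W^k)$ and*

$$
\|(B,\dot B)\|_{L^\infty\mathcal W^k}+\|\partial_t^kB\|_{L^4L^4}\le C\Big(\|(B,\dot B)(t_0)\|_{\mathcal W^k}+\|F_1\|_{L^1H^{k-1/2}}+\|F_2\|_{L^{4/3}W^{k,4/3}}\Big),
$$

*whenever the right side is finite.*

## 6. The Contraction Argument

Fix arbitrary data for (4) of finite strong norm. For $T\le1$, let $\mathcal Z_T$ be the set of triples $(Z,A,a)$ on $[0,T]$ that take the prescribed values at $t=0$ and satisfy $PA=A$, $Pa=0$ and

$$
\|Z\|_{L^\infty\mathcal H^2}+\|\dot Z\|_{L^\infty\mathcal L^2}\le R_1,\qquad \|(A,\dot A)\|_{L^\infty\mathcal W^1}+\|a\|_{W^{1,\infty}H^2}\le R_2 .
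$$

With $\delta$ denoting the difference of two triples, we use the metric

$$
d=\|\delta Z\|_{L^\infty\mathcal L^2}+\|\delta A\|_{L^\infty H^{1/2}}+\|\delta A\|_{L^4L^4}+\|\delta a\|_{L^\infty H^1}.
$$

By weak-$*$ compactness the defining bounds survive $d$-limits, so $(\mathcal Z_T,d)$ is complete. Let $\Phi(Z,A,a)=(\tilde Z,\tilde A,\tilde a)$ be the solution, with the given data, of

$$
\begin{aligned}
i\partial_t\tilde Z&=H_{\mathcal A}\tilde Z+F,\qquad F=(R_{\mathcal A}+u)Y+\mathcal N(Y,Z),\\
(\Box+1)\tilde A&=\theta PJ+A,\\
\partial_t^2\tilde a&=\mathcal G(1-P)J .
\end{aligned}
$$

Here $J$ is computed from $(Z,\mathcal A)$. By Corollary 10 and Lemma 11, $\Phi(Z,A,a)$ has the regularity of a strong solution.

**Lemma 12.** *There are $R_1$, $R_2$ and $T_0>0$, depending only on a bound for the strong norm of the data, such that $\Phi$ maps $\mathcal Z_T$ into itself for $T\le T_0$.*

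*Proof.* Let $C_0$ denote constants depending only on that bound. By Lemmas 6(b) and 11, the norm of $(\tilde A,\tilde a)$ in the definition of $\mathcal Z_T$ is at most $C_0+TC_{R_1,R_2}$. We choose $R_2=C_0+1$.

Put $\nu=\|\tilde Z\|_{L^\infty\mathcal H^2}+\|\partial_t\tilde Z\|_{L^\infty\mathcal L^2}$. By (10) and (14),

$$
\|\dot R_{\mathcal A}\tilde Z\|_2+\|\dot F\|_2\le C_{R_1,R_2}(1+\nu).
$$

The values $F(0)$ and $\partial_t\tilde Z(0)$ depend only on the data. So (13) gives

$$
\|\partial_t\tilde Z\|_2+\|\tilde Z\|_2+\|F\|_2\le C_0+TC_{R_1,R_2}(1+\nu).
$$

The equation and Lemma 6(a) now yield $\nu\le C_{R_2}\big(C_0+TC_{R_1,R_2}(1+\nu)\big)$. Choose $R_1=2C_{R_2}C_0+1$, and then $T_0$ small. $\square$

**Lemma 13.** *On $\mathcal Z_T$, the map $\Phi$ is Lipschitz with constant $C_{R_1,R_2}T^{3/4}$.*

*Proof.* Mark the second triple with primes, and put $\tilde X'=Y+\tilde Z'$. Then

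$$
(i\partial_t-H_{\mathcal A})\delta\tilde Z=2i\,\delta\mathcal A\cdot\nabla\tilde X'+\big(i\operatorname{div}\delta a+\delta\mathcal A\cdot(\mathcal A+\mathcal A')\big)\tilde X'+\delta\mathcal N .
$$

By (9), the $\mathcal L^2$-norm of the right side is at most

$$
C_{R_1,R_2}\big(\|\delta\mathcal A\|_{L^2}+\|\delta\mathcal A\|_{L^4}+\|\delta a\|_{H^1}+\|\delta Z\|_2\big).
$$

Hence (13) bounds $\|\delta\tilde Z\|_{L^\infty\mathcal L^2}$ by $C_{R_1,R_2}T^{3/4}d$.

Write $\delta J=\nabla f+r$ as in Lemma 6(c). Then $P\delta J=Pr$, and $P$ is bounded on $L^2$ and on $L^{4/3}$. Lemma 11 with $k=0$ gives the same bound for $\delta\tilde A$.

The gradient does enter the equation for $\tilde a$, but there $\mathcal G$ gains two derivatives. Since $\|\delta J\|_{H^{-1}}\le C_{R_1,R_2}d$, we get $\|\delta\tilde a\|_{W^{1,\infty}H^1}\le C_{R_1,R_2}Td$. $\square$

Banach's theorem gives a strong solution of (4) on an interval whose length depends only on a bound for the strong norm of the data. The bounds on $Y$ are uniform in time, so this holds from any initial time.

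## 7. Uniqueness

**Lemma 14.** *Consider two strong solutions of (4) on $[0,T]$ with strong norms at most $R$. Then*

$$
\mathfrak d(t)=\|\delta Z\|_2+\|(\delta A,\delta\dot A)\|_{\mathcal W^0}+\|\delta a\|_{H^1}+\|\delta\dot a\|_{H^1}
$$

*satisfies $\mathfrak d(t)\le C_{R,T}\,\mathfrak d(0)$. In particular, strong solutions are determined by their data.*

*Proof.* Repeat the estimates of Lemma 13 on an interval $[t_0,t_0+\tau]$ with $\tau\le1$, now keeping the initial values. They give

$$
d+\sup\mathfrak d\le C_R\big(\mathfrak d(t_0)+\tau^{3/4}d\big).
$$

Choose $\tau$ so that the last term can be absorbed, and iterate. $\square$

**Lemma 15.** *A solution of (1) is determined by $\gamma^{\rm in}$, $A_0$ and $A_1$, and $\gamma(t)$ is unitarily equivalent to $\gamma^{\rm in}$.*

*Proof.* Let $(Z,A,a)$ be the strong solution with initial amplitude $X_0$. By the sentence following (10), Theorem 9 applies to its full Hamiltonian $H(t)$, both in $L^2$ and in $\mathcal L^2$, and $\Sigma Y$ is Lipschitz in $\mathcal L^2$. Thus $X(t)=\mathscr U(t,0)X_0$, which gives the unitary equivalence.

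Let $X_0'$ be another admissible amplitude with $X_0'X_0'^*=\gamma^{\rm in}$. Solve the linear equation $i\dot Z'=HZ'+\Sigma Y$ with $Z'(0)=X_0'-Y(0)$ by Corollary 10. Then $X'=Y+Z'$ equals $\mathscr U(t,0)X_0'$, so $X'X'^*=XX^*$. Therefore $(Z',A,a)$ is a strong solution of (4) with initial amplitude $X_0'$, and by Lemma 14 it is the only one. It defines the same $(\gamma,\varphi,A)$. $\square$

## 8. The Energy Estimate

The energy of the gas is infinite. We use instead the finite functional $\mathcal E=\mathcal K+\mathcal P+\mathcal F$, where

$$
\begin{aligned}
\mathcal K(Z,\mathcal A)&=\|DZ\|_2^2+\big(Z,(v_0-\kappa K_{\gamma_0})Z\big)+2\operatorname{Re}(Z,R_{\mathcal A}Y)+\|\mathcal AY\|_2^2,\\
\mathcal P&=\int u\varrho+\frac12\int V\varrho-\frac\kappa2(Q,K_Q),\\
\mathcal F&=\frac12\Big(\|\dot A\|_{L^2}^2+\|\nabla A\|_{L^2}^2+\|\dot a\|_{H^1}^2\Big).
\end{aligned}
$$

Note that $\int V\varrho=\|V\|_{H^1}^2$. Expanding $D$ and using that the background has no current, we also have

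$$
\mathcal K=(Z,hZ)-2\int\mathcal A\cdot\operatorname{Im}\langle X,\nabla X\rangle+\int|\mathcal A|^2|X|^2 .\tag{15}
$$

The functional $\mathcal E$ is not conserved, but its derivative grows only quadratically in the norms that it controls.

**Lemma 16.** *A strong solution with data (11) satisfies*

$$
\frac{d}{dt}\|Z\|_2^2=2\operatorname{Im}(Z,\Sigma Y),\qquad \frac{d\mathcal E}{dt}=2\operatorname{Re}(Z,\Sigma\dot Y).\tag{16}
$$

*With $C$ depending on the data but not on the interval of existence,*

$$
\|Z\|_{\mathcal H^1}+\|V\|_{H^1}+\|A\|_{H^1}+\|\dot A\|_{L^2}+\|a\|_{H^2}+\|\dot a\|_{H^2}\le Ce^{Ct}.\tag{17}
$$

*Proof.* The first identity follows from (5). For the second, note that $Z$, $Q$ and $R_{\mathcal A}Y$ are $C^1$ in $\mathcal L^2$ and that $\varrho$ is $C^1$ in $L^2$, while $D^2Z$ and $K_Q$ are continuous in $\mathcal L^2$. Each symmetric quadratic form $q$ in $\mathcal E$ may therefore be differentiated by means of $q(U')-q(U)=\operatorname{Re}q(U'-U,U'+U)$. Because $YY^*$ is constant,

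$$
\dot Q=\dot ZX^*+X\dot Z^*+\dot YZ^*+Z\dot Y^*,\qquad \dot\varrho=2\operatorname{Re}\big(\langle\dot Z,X\rangle+\langle Z,\dot Y\rangle\big).
$$

The terms in $\dot{\mathcal K}+\dot{\mathcal P}$ fall into three groups.

- Those containing $\dot Z$ sum to $2\operatorname{Re}(\dot Z,HZ+\Sigma Y)=2\operatorname{Re}(\dot Z,i\dot Z)=0$.
- Those containing $\dot Y$ sum to $2\operatorname{Re}(Z,\Sigma\dot Y)$, since $|Y|^2$ is constant in time.
- By (15), those containing $\dot{\mathcal A}$ sum to $-\int\dot{\mathcal A}\cdot J$.

The field equations give $\dot{\mathcal F}=\int\dot{\mathcal A}\cdot J$; for $\theta=0$ recall that $A=0$. This proves (16).

By Lemma 8, $\|X(t)\|=\|X_0\|$. So $X$ and $Z=X-Y$ are bounded in operator norm, uniformly in time. From $Q=ZX^*+YZ^*$ we get

$$
DQ=(DZ)X^*+(pY)Z^*-(\mathcal AY)Z^* .
$$

Together with (8), this gives the linear bounds

$$
\|Q\|_2\le C\|Z\|_2,\qquad \|K_Q\|_2\le C\big(\|DZ\|_2+\|Z\|_2+\|\mathcal A\|_{L^2}\big).\tag{18}
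$$

For $U\in\{Y,\dot Y\}$, the identity $R_{\mathcal A}=-D\cdot\mathcal A-\mathcal A\cdot p$ gives

$$
|(Z,R_{\mathcal A}U)|\le C\|\mathcal A\|_{L^2}\big(\|DZ\|_2+\|Z\|_2\big).\tag{19}
$$

Finally, by (7) and the Gagliardo–Nirenberg inequality,

$$
\Big|\int u\varrho\Big|\le C\big(\|Z\|_2+\|Z\|_4^2\big)\le C\big(\|Z\|_2+\|Z\|_2^{1/2}\|DZ\|_2^{3/2}\big).
$$

Young's inequality now shows that, for $C_1$ large enough,

$$
\mathcal E_1=\mathcal E+C_1\big(1+\|Z\|_2^2+\|\mathcal A\|_{L^2}^2\big)
$$

is bounded above and below by positive multiples of

$$
\mathcal M=1+\|Z\|_2^2+\|DZ\|_2^2+\|\mathcal A\|_{L^2}^2+\|V\|_{H^1}^2+\mathcal F .
$$

By (18) and (19), $|(Z,\Sigma U)|\le C\mathcal M$ for $U\in\{Y,\dot Y\}$. Also $\|\mathcal A\|_{L^2}\|\dot{\mathcal A}\|_{L^2}\le C\mathcal M$. Hence $\dot{\mathcal E}_1\le C\mathcal E_1$, and $\mathcal M\le Ce^{Ct}$.

Since $\dot a$ is a gradient, (12) bounds $\|\dot a\|_{H^2}$, and integration in time bounds $\|a\|_{H^2}$. Lastly,

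$$
\|\nabla Z\|_2\le\|DZ\|_2+\|\mathcal A\|_{L^6}\|Z\|_3,\qquad \|Z\|_3\le C\|Z\|_2^{1/2}\|DZ\|_2^{1/2}.
$$

This proves (17). $\square$

## 9. Global Existence

Suppose that the maximal strong solution with data (11) has a finite lifespan $T^*$. The left side of (17) is then bounded on $[0,T^*)$ by some $M$. In this section $\lesssim$ allows constants depending only on $M$, the background and the defect. For $I=[t_0,t_0+\tau]\subset[0,T^*)$ with $\tau\le1$, put

$$
N=1+\|Z\|_{L^\infty(I;\mathcal H^2)},\qquad \Gamma=1+\|(A,\dot A)\|_{L^\infty(I;\mathcal W^1)}+\|\dot A\|_{L^4(I;L^4)}.
$$

Both are finite, the second by Lemmas 6(b) and 11. By (7), $\|X\|_\infty\lesssim N^{1/2}$ on $I$.

**Lemma 17.** *We have*

$$
\|\nabla Z\|_{L^{8/3}(I;\mathcal L^4)}\lesssim N^{1/2},\qquad \|\nabla Z\|_{L^{16/3}(I;\mathcal L^{8/3})}\lesssim N^{1/4}.
$$

*Proof.* Call $(q,r)$ admissible if $2/q+3/r=3/2$ and $q>2$. For two admissible pairs, the Strichartz estimate [4, Theorem 2.3.3] on an interval with left endpoint $s$ reads

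$$
\|\xi\|_{L^qL^r}\le C\big(\|\xi(s)\|_{L^2}+\|(i\partial_t+\Delta)\xi\|_{L^{\tilde q'}L^{\tilde r'}}\big).
$$

By Minkowski's inequality it extends to Hilbert space valued functions. We apply it to $\nabla Z$. By (5),

$$
(i\partial_t+\Delta)Z=(R_{\mathcal A}+u)X+v_0Z+\mathcal N .
$$

The gradient of the right side is a sum $F_1+F_2+F_3$ of the following terms.

- $F_1$ collects $\nabla\mathcal A\,\nabla Z$, $\mathcal A\,\nabla^2Z$, $\mathcal A\,\nabla\mathcal A\,X$ and $u\nabla Z$. Each is a product of factors in $L^2$ and $L^6$, and possibly $X$. So $\|F_1\|_{3/2}\lesssim N$.
- $F_2=(\nabla u)X$ satisfies $\|F_2\|_{4/3}\lesssim N^{1/2}$.
- $F_3$ collects $\nabla\mathcal A\,\nabla Y$, $\mathcal A\,\nabla^2Y$, $u\nabla Y$, $(\nabla\operatorname{div}a)X$, $(\operatorname{div}a+|\mathcal A|^2)\nabla X$, $\nabla(v_0Z)$ and $\nabla\mathcal N$, up to constant coefficients. Using (10) and $\operatorname{div}a,|\mathcal A|^2\in L^2\cap L^3$, we get $\|F_3\|_2\lesssim N$.

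Divide $I$ into at most $2N^{4/3}$ intervals of length $\ell\le N^{-4/3}$. On each of them, measure $F_1$ in $L^{4/3}\mathcal L^{3/2}$, $F_2$ in $L^{8/5}\mathcal L^{4/3}$ and $F_3$ in $L^1\mathcal L^2$. This gives

$$
\|\nabla Z\|_{L^q\mathcal L^r}\lesssim1+\ell^{3/4}N+\ell^{5/8}N^{1/2}+\ell N\lesssim1 .
$$

Summing the $q$-th powers yields $\|\nabla Z\|_{L^q(I;\mathcal L^r)}\lesssim N^{4/(3q)}$. Take $q=8/3$ and $q=16/3$. $\square$

**Lemma 18.** *Put $N_0=1+\|Z(t_0)\|_{\mathcal H^2}$ and $\Gamma_0=1+\|(A,\dot A)(t_0)\|_{\mathcal W^1}$. There is $\tau_0>0$, depending only on $M$, such that $N+\Gamma^2\lesssim N_0+\Gamma_0^2$ whenever $\tau\le\tau_0$.*

*Proof.* We begin with the field. Taking the curl of the current removes the second derivatives of $X$:

$$
|\operatorname{curl}J|\lesssim|\nabla Z|^2+|\nabla Z|+(1+|Z|^2)|\nabla\mathcal A|+|\mathcal A|(1+|Z|)(1+|\nabla Z|).
$$

By Lemma 17 and Hölder's inequality in time, the first term has $L^{4/3}L^{4/3}$-norm $\lesssim\tau^{3/8}N^{1/2}$. The terms $|Z|^2|\nabla\mathcal A|$ and $|\mathcal A|(1+|Z|)|\nabla Z|$ are $\lesssim N^{1/2}$ in $L^{4/3}$ at each time. The remaining terms are $\lesssim1$ in $L^2$. Now write

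$$
PJ=\mathcal GPJ+\mathcal G\operatorname{curl}\operatorname{curl}J .
$$

The first summand is bounded in $H^{1/2}$ by Lemma 6(b). The operator $\mathcal G\operatorname{curl}$ maps $L^{4/3}$ to $W^{1,4/3}$ and $L^2$ to $H^1$. Lemma 11 with $k=1$, applied to $(\Box+1)A=\theta PJ+A$, therefore gives

$$
\Gamma\lesssim\Gamma_0+\tau^{3/8}N^{1/2}.\tag{20}
$$

We turn to $Z$. By (5), (10) and Lemma 6(a), the quantities $1+\|Z\|_{\mathcal H^2}$ and $1+\|\dot Z\|_2$ are comparable. So (13) gives

$$
N\lesssim N_0+\int_I\Big(\|\dot R_{\mathcal A}X\|_2+\|(R_{\mathcal A}+u)\dot Y\|_2+\|\partial_t\mathcal N\|_2\Big)dt .
$$

The last two terms of the integrand are $\lesssim N$. By (14),

$$
\|\dot R_{\mathcal A}X\|_2\lesssim\|\dot{\mathcal A}\|_{L^4}\big(\|\nabla Z\|_4+N^{1/2}\big)+N^{1/2}.
$$

Since $\|\dot{\mathcal A}\|_{L^4L^4}\lesssim\Gamma$, Lemma 17 yields

$$
N\lesssim N_0+\tau^{3/8}\Gamma N^{1/2}+\tau N.\tag{21}
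$$

Adding (21) to the square of (20), we find

$$
N+\Gamma^2\lesssim N_0+\Gamma_0^2+\tau^{3/8}(N+\Gamma^2).
$$

The last term is absorbed when $\tau_0$ is small. $\square$

*Proof of Theorem 1.* Finitely many applications of Lemma 18, together with (17), bound the strong norm on $[0,T^*)$. Section 6 then extends the solution beyond $T^*$, a contradiction. So the strong solution is global, and Lemma 8 turns it into a solution of (1). Uniqueness and unitary equivalence are Lemma 15. The exponential bound follows from (12) and (17). $\square$

## 10. Stability of the Fermi Sea

*Proof of Theorem 2.* We may assume $\mathcal T(\gamma^{\rm in})<\infty$. The operator $m=k_--\mu$ is bounded and self-adjoint, and $Ym=-hY=-i\dot Y$. Put

$$
\mathcal K_*(Z,\mathcal A)=\mathcal K(Z,\mathcal A)+(Z,Zm).
$$

Left and right multiplications commute, so (5) gives

$$
\frac d{dt}(Z,Zm)=2\operatorname{Im}(Z,\Sigma Ym)=-2\operatorname{Re}(Z,\Sigma\dot Y).
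$$

This cancels the derivative of $\mathcal E$ in (16). Moreover $\dot a=\mathcal G\nabla\varphi$ and $V=-\Delta\mathcal G\varphi$, so $\|\dot a\|_{H^1}^2+\|V\|_{H^1}^2=\|\nabla\varphi\|_{L^2}^2$. Hence

$$
\mathcal K_*(Z,a)+\tfrac12\|\nabla\varphi\|_{L^2}^2\quad\text{is conserved.}\tag{22}
$$

Next we relate $\mathcal K_*$ to $\mathcal T$ at a fixed time $t$. Consider any $X=Y+Z$ with $Z\in\mathcal H^2$ and $\|X\|\le1$, and put $L=-k_-^{1/2}(ZY^*+YZ^*)k_-^{1/2}$. Since $Y=\gamma_0e^{-ith}$,

$$
\begin{aligned}
k_-^{1/2}(1-XX^*)k_-^{1/2}&=L-k_-^{1/2}ZZ^*k_-^{1/2},\\
k_-^{1/2}(1-X^*X)k_-^{1/2}&=e^{ith}Le^{-ith}-k_-^{1/2}Z^*Zk_-^{1/2}.
\end{aligned}
$$

In particular $L\ge0$, and both left sides have finite trace exactly when $L$ does. Let $c$ be the trace of the second left side. Using $k_+^{1/2}Y=0$, we obtain

$$
\mathcal T(XX^*)=\|k_+^{1/2}Z\|_2^2-\|k_-^{1/2}Z\|_2^2+\|Zk_-^{1/2}\|_2^2+c=\mathcal K_*(Z,0)+c .\tag{23}
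$$

The number $c$ depends only on $X^*X$. It is thus unchanged by the evolution and by multiplying $X$ by a phase. It is finite by (23) at $t=0$.

It remains to undo the gauge. For real $\lambda\in C_0^\infty$, set $X_s=e^{-is\lambda}X$, $Z_s=X_s-Y$ and $\mathcal A_s=(1-s)\nabla\lambda$. Let $D_s$ and $J_s$ be the corresponding covariant derivative and current. Then

$$
\partial_s\mathcal K(Z_s,\mathcal A_s)=-2\operatorname{Im}\big(\lambda X_s,(D_s^2+v_0)X_s-hY\big)+\int\nabla\lambda\cdot J_s=2\operatorname{Im}(Z_s,\lambda hY).
$$

Here we used $2\operatorname{Im}\langle X_s,D_s^2X_s\rangle=-\operatorname{div}J_s$ and $\operatorname{Im}\langle Y,hY\rangle=0$. On the other hand,

$$
\partial_s(Z_s,Z_sm)=2\operatorname{Im}(Z_s,\lambda Ym)=-2\operatorname{Im}(Z_s,\lambda hY).
$$

So $\mathcal K_*(Z_s,\mathcal A_s)$ does not depend on $s$, and (23) gives

$$
\mathcal T\big(e^{-i\lambda}XX^*e^{i\lambda}\big)=\mathcal K_*(Z,\nabla\lambda)+c .
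$$

Choose a sequence $\lambda_j\in C_0^\infty$ with $\nabla\lambda_j\to a(t)$ in $H^1$ and $\lambda_j\to\Lambda(t)$ almost everywhere. The operators on the left converge strongly to $\gamma(t)$. Fatou's lemma and (15) give

$$
\mathcal T(\gamma(t))\le\mathcal K_*(Z(t),a(t))+c .
$$

Equality holds at $t=0$, where $a=0$. The theorem now follows from (22). $\square$
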